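\documentclass[reqno,12pt]{amsproc}

\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\DeclareMathOperator{\Lip}{Lip}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\gp}{\mathsf{GP}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\numberwithin{definition}{section}

\begin{document}
\title{Graph Paper and Linear Extension of Sobolev Functions from Arbitrary Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the traces on an arbitrary closed set in $\dR^n$ of functions with
$m$ derivatives in $L^p$ admit a bounded linear extension operator when $m=1$
and $1<p<\infty$, and when $m\geqslant2$ and $\max(1,n/2)<p<\infty$. The theorem
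of Fefferman, Israel and Luli covers $p>n$. In the plane this settles the
problem for all $m$ and all $1<p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The homogeneous Sobolev space $L^{m,p}=L^{m,p}(\dR^n)$ consists of the functions
whose distributional derivatives of order $m$ satisfy
\begin{equation}\label{eq:1.1}
  \|\nabla^mF\|_p^p=\int_{\dR^n}|\nabla^mF|^p\,dx<\infty .
\end{equation}
If $p>n/m$ these functions are continuous, and the trace of $F$ on a set $E$ is
its restriction. If $m=1$ and $p\leqslant n$ we take $E$ closed. The trace is
then the restriction of the quasicontinuous representative, defined
quasi-everywhere (q.e.), that is, up to a set of $p$-capacity zero \cite{AH}.
The Sobolev version of Whitney's extension problem asks for a \emph{linear} map
$T$ that assigns to each trace $f$ a function $Tf$ with that trace, such that
\begin{equation}\label{eq:1.2}
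  \|\nabla^mTf\|_p\leqslant C\inf\{\|\nabla^mF\|_p: F\text{ has trace }f\}.
\end{equation}
For $p=2$ one can take the minimizer. For other $p$ the minimizer does not in
general depend linearly on $f$.

When $p>n$ such an operator exists for every $E$. This is due to Shvartsman
\cite{Sh1} for $m=1$, to Israel \cite{I} and Shvartsman \cite{Sh2} for $m=n=2$,
and to Fefferman, Israel and Luli \cite{FIL} in general, building on Fefferman's
work on $C^m$ \cite{F}. For $p\leqslant n$, $p\neq2$, the results known to us
either restrict the set or lose something in the exponent. For $m=1$ they cover
Ahlfors regular sets \cite{JW} and thick sets \cite{Ry,TV}, and arbitrary compact
sets with an extension into $W^{1,p-\varepsilon}$ \cite{T}. For $m\geqslant2$ the
first open case is $L^{2,p}(\dR^2)$ with $1<p<2$. There an operator was
constructed for a particular fractal set in \cite{DFRS}, using a theorem of
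Fefferman and Klartag on symmetric trees \cite{FK}, and for a larger family of
sets the question was shown in \cite{CI} to be equivalent to one about weighted
trees.

The main results of this paper give a linear operator satisfying (\ref{eq:1.2}),
with no geometric hypothesis on $E$ and with $C$ depending only on $m,n,p$, in
two ranges:
\begin{equation}\label{eq:1.3}
  m=1,\quad 1<p<\infty;\qquad\qquad m\geqslant2,\quad\max(1,n/2)<p<\infty .
\end{equation}
These are Theorems \ref{thm:4.1} and \ref{thm:6.2}, and they also hold for the
inhomogeneous spaces $W^{m,p}$. For $1<p<\infty$ this settles the problem in the
plane for every $m$, in every dimension for $m=1$, and in every dimension for
$m=2$ throughout the range $p>n/m$. We do not reach the range
$n/m<p\leqslant n/2$ when $m\geqslant3$ and $n\geqslant3$.

Strichartz \cite{St} showed that finite energy can
be read off from uniformly bounded trace norms on finer and finer sheets of
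``graph paper.'' The function is recovered by filling in the squares of each
sheet and taking a weak limit. We adopt his terminology, and our proofs also involve uniform estimates at a
finite level and a weak limit. For an arbitrary set, however, no single sheet is
suitable everywhere, so we let each point choose its own sheet according to a
weight. In section \ref{sec:2} we show that the operator may be allowed to depend
on the weight, since a convex combination removes the dependence. In section
\ref{sec:3} we construct the resulting partitions of unity and deduce a linear
selection theorem. Section \ref{sec:4} treats $m=1$, and sections \ref{sec:5} and
\ref{sec:6} treat $m\geqslant2$.

Several ideas are borrowed. Majorizing by $A_1$ weights is the basis of
extrapolation theory \cite{RdF}, and Shvartsman \cite{Sh3} used the associated
metrics to extend Sobolev jets when $p>n$. A minimax argument like the one in
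section \ref{sec:2} is used for vertex sparsifiers of graphs \cite{Mo}.
Partitions of unity that are Lipschitz into $\ell^1$ are central in \cite{LN}.
Lipschitz selections were applied to linear extension in \cite{BS}, and our
induction on the dimension of the target is in the spirit of \cite{FS}. Section
\ref{sec:6} follows the outline of Fefferman's induction \cite{F,FIL}, with a
translation invariant space of polynomials used as in \cite{CFIK}. We do not use
the theorems of those papers.

\section{Weights}\label{sec:2}

Functions are real valued and balls are closed. We write $\lambda B$ for the
concentric dilate of a ball or cube, $\cP_j$ for the polynomials of degree at most
$j$, and $\cP=\cP_{m-1}$. Let $1<p<\infty$. With the norm
$\|\nabla^mF\|_p+\|F\|_{L^p(B(0,1))}$ the space $L^{m,p}$ is a reflexive Banach
space, and $C_c^\infty+\cP$ is dense in it \cite{HK}. Weak limits of bounded
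sequences are taken along a fixed free ultrafilter, so they always exist and
depend linearly on the sequence. Unless we say otherwise, constants depend only
on $m,n,p$ and the parameters $r\geqslant1$, $K\geqslant 1$ of the next definition.

\begin{definition}\label{dfn:2.1}
A \emph{weight} is a positive continuous function $w$ on $\dR^n$ such that, for
every ball $B$,
\begin{equation}\label{eq:2.1}
  \Big(\frac1{|B|}\int_Bw^r\Big)^{1/r}\leqslant Kw_B,\qquad\text{where } w_B=\min_Bw .
\end{equation}
\end{definition}

If $B'\subset B$ have radii $t'$ and $t$, it follows that
\begin{equation}\label{eq:2.2}
  w_B\leqslant w_{B'}\leqslant K(t/t')^{n/r}w_B .
\end{equation}

\begin{example}\label{ex:1}
Let $1\leqslant r<p$ and $q=(r+p)/2$. Let $g\geqslant0$ be continuous, compactly
supported and not identically zero. Put $w=(\mathcal Mg^q)^{1/q}$, where
$\mathcal M$ is the centered maximal operator. Then $w$ is positive, and it is
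continuous because $g^q$ is uniformly continuous. Coifman and Rochberg \cite{CR}
proved that $(\mathcal Mh)^{\sigma}$ is an $A_1$ weight for $0<\sigma<1$, with
constant depending only on $n$ and $\sigma$. So (\ref{eq:2.1}) holds with
$K=K(n,p,r)$. By the maximal theorem,
\begin{equation}\label{eq:2.3}
  g\leqslant w\qquad\text{and}\qquad\|w\|_p\leqslant C\|g\|_p .
\end{equation}
\end{example}

\begin{theorem}\label{thm:2.2}
Let $r$ and $K$ be as in Example \ref{ex:1}, and let $\Lambda$ be a continuous
linear map of $L^{m,p}$ onto a finite dimensional space $Y$. Suppose that for
every weight $w$ there is a linear map $T_w:Y\to C^\infty(\dR^n)$ such that, for
$F\in C_c^\infty+\cP$,
\begin{equation}\label{eq:2.4}
  |\nabla^mF|\leqslant w\text{ on }\dR^n\quad\Longrightarrow\quad
  |\nabla^mT_w\Lambda F|\leqslant C_0w\text{ on }\dR^n .
\end{equation}
Then some finite convex combination $T$ of the maps $T_w$ satisfies
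\begin{equation}\label{eq:2.5}
  \|\nabla^mT\Lambda F\|_p\leqslant CC_0\|\nabla^mF\|_p\qquad\text{for all }F\in L^{m,p}.
\end{equation}
\end{theorem}
\begin{proof}
Give $Y$ the seminorm $\inf\{\|\nabla^mF\|_p:\Lambda F=f\}$. Its kernel is
$\Lambda\cP$, and by (\ref{eq:2.4}) every $T_w$ maps this kernel into $\cP$. So we
may assume $Y\neq\Lambda\cP$. By density and finite dimensionality there are
$F_1,\dots,F_N\in C_c^\infty$ with $0<\|\nabla^mF_i\|_p\leqslant2$ such that the
convex hull of the $\Lambda F_i$ contains the unit ball of $Y$ modulo
$\Lambda\cP$. It suffices to bound the $N$ numbers $\|\nabla^mT\Lambda F_i\|_p$.

For $w$ as in Example \ref{ex:1}, let $v_w\in\dR^N$ have coordinates
$\|\nabla^mT_w\Lambda F_i\|_p^p$. They are finite because $w\in L^p$ and each
$|\nabla^mF_i|$ is bounded by a multiple of $w$. Given $\lambda_i\geqslant0$ with
$\sum\lambda_i=1$, let $w$ be the weight that comes from
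$g=(\sum\lambda_i|\nabla^mF_i|^p)^{1/p}$. If $\sum|c_i|^{p/(p-1)}\leqslant1$, then
$F=\sum c_i\lambda_i^{1/p}F_i$ satisfies $|\nabla^mF|\leqslant g\leqslant w$. We
apply (\ref{eq:2.4}) and take the supremum over $(c_i)$ at each point to get
\[
  \sum_i\lambda_i|\partial^\alpha T_w\Lambda F_i|^p\leqslant C_0^pw^p\qquad\text{for }|\alpha|=m .
\]
Integration and (\ref{eq:2.3}) give $\lambda\cdot v_w\leqslant(CC_0)^p$.

It follows that the convex hull of the vectors $v_w$ meets the open convex set
$\{v:\max_iv_i<2(CC_0)^p\}$. Otherwise a separating functional would have
nonnegative coefficients $\lambda_i$, which we may normalize to have sum $1$, and
would be at least $2(CC_0)^p$ on every $v_w$. Since
$\|\nabla^mT\Lambda F_i\|_p^p$ is convex in $T$, the corresponding convex
combination of the $T_w$ satisfies (\ref{eq:2.5}).
\end{proof}

\section{Graph paper partitions}\label{sec:3}

For $k\in\dZ$ let $\gp_k$ be the family of closed dyadic cubes of side $2^k$.
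Their boundaries form the $k$-th sheet of graph paper. On each sheet fix a smooth
partition of unity $\{\psi_Q:Q\in\gp_k\}$ made of translates and dilates of one
nonnegative function, with $\psi_Q$ supported in $2Q$.

Fix a weight $w$, and let $d(x,y)$ be the infimum of $\int_\gamma w\,ds$ over paths
from $x$ to $y$. Write $w(x,t)=w_{B(x,t)}$ and
\begin{equation}\label{eq:3.1}
  W_x(t)=\int_0^tw(x,\tau)\,d\tau,\qquad \delta(x,y)=W_x(|x-y|)+W_y(|x-y|).
\end{equation}
Since $w(x,t)$ is nonincreasing in $t$, the function $W_x$ is concave.

\begin{proposition}\label{prop:3.1}
a) If $F$ is Lipschitz on a ball $B$ of radius $t$ and $|\nabla F|\leqslant w$
there, then
\begin{equation}\label{eq:3.2}
  \Big|F(z)-\frac1{|B|}\int_BF\Big|\leqslant CW_z(t)\qquad\text{for }z\in B .
\end{equation}
In particular, if $B=B(x,|x-y|)$ then $|F(x)-F(y)|\leqslant C\delta(x,y)$.

b) We have $\frac12\delta(x,y)\leqslant d(x,y)\leqslant C\delta(x,y)\leqslant C|x-y|(w(x)+w(y))$.
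\end{proposition}
\begin{proof}
The left side of (\ref{eq:3.2}) is at most $C\int_{B(z,2t)}w(y)|z-y|^{1-n}dy$. By
(\ref{eq:2.1}) the annulus $\tau/2<|z-y|\leqslant\tau$ contributes at most
$C\tau w(z,\tau)$. The sum over $\tau=2t,t,t/2,\dots$ is at most
$CW_z(2t)\leqslant2CW_z(t)$. This proves a).

A path from $x$ is still in $B(x,\tau)$ after arclength $\tau$, so
$d(x,y)\geqslant W_x(|x-y|)$. This gives the first inequality of b). The second
is a) for $F=d(x,\cdot)$, and the third holds because $w(x,\tau)\leqslant w(x)$.
\end{proof}

We have no doubling estimate for $d$, but the next theorem serves in its place.
At scale $s$, the point $x$ uses the sheets whose side length $t$ makes $W_x(t)$
about $s$.

\begin{theorem}\label{thm:3.2}
Let $X\subset\dR^n$ be finite and $s>0$. There are finitely many functions
$\theta_i:X\to[0,1]$ with sum $1$, each vanishing outside a set of $d$-diameter at
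most $s$, such that
\begin{equation}\label{eq:3.3}
  \sum_i|\theta_i(x)-\theta_i(y)|\leqslant C\,d(x,y)/s\qquad\text{for }x,y\in X .
\end{equation}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:3.1} and a change of $s$, we may work with $\delta$ in
place of $d$ and allow diameters $Cs$. Replacing $w$ by $\max(w,c)$ for a small
$c>0$ does not change $\delta$ on $X\times X$, so we may assume
$W_x(\infty)=\infty$. Fix a Lipschitz function $\beta\geqslant0$ with support in
$[1,2]$ and integral $1$. Define
\begin{equation}\label{eq:3.4}
  \mu_x(t)=\frac{w(x,t)}s\,\beta\Big(\frac{W_x(t)}s\Big),\qquad
  \theta_Q(x)=\psi_Q(x)\int_{2^k}^{2^{k+1}}\mu_x(t)\,dt\quad\text{for }Q\in\gp_k .
\end{equation}
Each $\mu_x$ is a probability density with compact support in $(0,\infty)$. Hence
the $\theta_Q$, taken over all sheets, have sum $1$, and only finitely many are
nonzero on $X$. If $\theta_Q(x)$ and $\theta_Q(y)$ are both nonzero, then
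$W_x(2^k)$ and $W_y(2^k)$ are at most $2s$, and $|x-y|\leqslant2\sqrt n\,2^k$. By
concavity $\delta(x,y)\leqslant8\sqrt n\,s$.

For (\ref{eq:3.3}) we may assume $\delta=\delta(x,y)<s$. Let $h=|x-y|$. From
$B(x,t)\subset B(y,t+h)$ we get
\[
  (w(y,t)-w(x,t))_+\leqslant w(y,t)-w(y,t+h),
\]
and the integral of the right side over $t>0$ is at most $W_y(h)$. By symmetry
\begin{equation}\label{eq:3.5}
  \int_0^\infty|w(x,t)-w(y,t)|\,dt\leqslant\delta .
\end{equation}
In particular $|W_x-W_y|\leqslant\delta$, so $\mu_x$ and $\mu_y$ both vanish where
$W_x>3s$. Therefore
\[
  \int_0^\infty|\mu_x-\mu_y|\,dt\leqslant\frac{C\delta}s+\frac{C\delta}{s^2}
  \int_{\{W_x\leqslant3s\}}w(x,t)\,dt\leqslant\frac{C\delta}s .
\]
It remains to control the factors $\psi_Q$. If $\mu_x(t)\neq0$ then
$W_x(t)\geqslant s>W_x(h)$, so $t>h$, and concavity gives
$h/t\leqslant W_x(h)/W_x(t)\leqslant\delta/s$. For the sheet with
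$2^k\leqslant t<2^{k+1}$ we obtain
$\sum_{Q\in\gp_k}|\psi_Q(x)-\psi_Q(y)|\leqslant Ch/t\leqslant C\delta/s$. The two
estimates together prove (\ref{eq:3.3}).
\end{proof}

\begin{theorem}\label{thm:3.3}
Let $X\subset\dR^n$ be finite, let $Y$ be a vector space, and for each $x\in X$ let
$N_x$ be a seminorm on $Y\times\dR^D$. For $f\in Y$ and $\xi:X\to\dR^D$ put
\begin{equation}\label{eq:3.6}
  \|(f,\xi)\|=\max\Big(\Lip_d\xi,\ \max_{x\in X}N_x(f,\xi(x))\Big).
\end{equation}
There is a linear map $f\mapsto Sf$ such that $\|(f,Sf)\|\leqslant C\|(f,\xi)\|$
for all $f$ and $\xi$, where $C$ depends only on $n$, $K$ and $D$.
\end{theorem}
\begin{proof}
We use the maximum norm on $\dR^D$ and induction on $D$, the case $D=0$ being
trivial. Suppose first that some $v\neq0$ has $N_x(0,v)=0$ for all $x$. Choose $j$
with $|v_j|=|v|$. Replacing $\xi$ by $\xi-(\xi_j/v_j)v$ at most doubles
(\ref{eq:3.6}) and removes one coordinate, so the induction hypothesis applies.
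Otherwise $\|(0,\cdot)\|$ is a norm, and
\[
  s(x)=\max\{|\varphi(x)|:\|(0,\varphi)\|\leqslant1\}
\]
is positive, finite and $1$-Lipschitz for $d$. Extend each functional
$(0,\varphi)\mapsto\varphi_j(x)$ to all pairs by the Hahn--Banach theorem. This
gives linear maps $b_x:Y\to\dR^D$ with
\begin{equation}\label{eq:3.7}
  |\xi(x)-b_x(f)|\leqslant s(x)\|(f,\xi)\|\qquad\text{for all }f,\xi .
\end{equation}

Fix $z\in X$, and let $X_z=\{x\in X:d(x,z)\leqslant s(z)/2\}$. Choose $\varphi$ and
$j$ with $\|(0,\varphi)\|\leqslant1$ and $\varphi_j(z)=s(z)$. On $X_z$ we have
$\varphi_j\geqslant s(z)/2$ and $|\varphi|\leqslant2s(z)$. Let
$\|(f,\xi)\|\leqslant1$ and write $b=b_z(f)$. By (\ref{eq:3.7}),
$|\xi-b|\leqslant2s(z)$ on $X_z$. So $\gamma=(\xi_j-b_j)/\varphi_j$ satisfies
$|\gamma|\leqslant4$ and $\Lip_d\gamma\leqslant C/s(z)$ there. The function
$\xi'=\xi-\gamma\varphi$ has constant $j$-th coordinate $b_j$, and on $X_z$
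\begin{equation}\label{eq:3.8}
  \Lip_d\xi'\leqslant C,\qquad N_x(f,\xi'(x))+|\xi'(x)-b_z(f)|/s(z)\leqslant C .
\end{equation}
The second expression is a seminorm in $f$ and the remaining $D-1$ coordinates of
$\xi'(x)$. By the induction hypothesis there is $\xi^z:X_z\to\dR^D$, depending
linearly on $f$ alone, that satisfies (\ref{eq:3.8}) with a larger constant. In
particular $|\xi^z-\xi|\leqslant Cs(z)$ on $X_z$.

Take a smooth partition of unity $\{\chi(2^{-k}\,\cdot)\}_{k\in\dZ}$ on
$(0,\infty)$, with $\chi\geqslant0$ supported in $[\frac12,2]$. Multiply
$\chi(2^{-k}s(x))$ by the functions of Theorem \ref{thm:3.2} for the diameter
$2^k/100$. The nonzero products $\Theta_a$ form a partition of unity on $X$. Choose
$z_a$ with $\Theta_a(z_a)\neq0$. If $\Theta_a(x)\neq0$ then
$\frac14\leqslant s(x)/s(z_a)\leqslant4$, and $X_{z_a}$ contains every $y\in X$ with
$d(x,y)\leqslant s(x)/100$. Define
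\[
  Sf=\sum_a\Theta_a\xi^{z_a}.
\]
By convexity $N_x(f,Sf(x))\leqslant C$ and $|Sf(x)-\xi(x)|\leqslant Cs(x)$.

If $d(x,y)\geqslant\min(s(x),s(y))/100$, then both $s(x)$ and $s(y)$ are at most
$101\,d(x,y)$, and the last bound gives $|Sf(x)-Sf(y)|\leqslant Cd(x,y)$. In the
opposite case $\sum_a|\Theta_a(x)-\Theta_a(y)|\leqslant Cd(x,y)/s(x)$, and the same
conclusion follows from
\[
  Sf(x)-Sf(y)=\sum_a\Theta_a(x)\big(\xi^{z_a}(x)-\xi^{z_a}(y)\big)
  +\sum_a\big(\Theta_a(x)-\Theta_a(y)\big)\big(\xi^{z_a}(y)-\xi(y)\big).\qedhere
\]
\end{proof}

Several seminorms may be attached to the same point, by taking their maximum. When
$X$ is a single point, the theorem is the familiar fact that a seminorm can be
minimized over $D$ of its variables by a linear rule, up to a factor depending on
$D$. We call this the one point case.

\section{First order traces}\label{sec:4}

Let $m=1$. For a closed set $E$, let $I_E$ be the closed subspace of $L^{1,p}$ of
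functions that vanish q.e.\ on $E$. An extension operator is the same as a linear
map on $L^{1,p}$ that preserves traces and annihilates $I_E$.

\begin{theorem}\label{thm:4.1}
Let $1<p<\infty$ and let $E\subset\dR^n$ be closed. There is a linear map
$T:L^{1,p}\to L^{1,p}$ with $TF=F$ q.e.\ on $E$, with $TF=0$ for $F\in I_E$, and
with
\begin{equation}\label{eq:4.1}
  \|\nabla TF\|_p\leqslant C(n,p)\|\nabla F\|_p .
\end{equation}
\end{theorem}
\begin{proof}
If $E$ has capacity zero take $T=0$. Assume that $E$ has positive capacity and,
for now, that it is compact. Take $r=1$ in Definition \ref{dfn:2.1}.

For $Q\in\gp_k$ let $F_Q$ be the mean of the trace of $F$ on $\partial Q$. The
$L^1$ trace inequality and the Poincar\'e inequality give
\begin{equation}\label{eq:4.2}
  \Big|F_Q-\frac1{|Q|}\int_QF\Big|\leqslant\frac{C2^k}{|Q|}\int_Q|\nabla F| .
\end{equation}
Let $\cQ_k$ be the finite set of $Q\in\gp_k$ for which $3Q$ meets $E$, and let
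$\Lambda_kF=(F_Q)_{Q\in\cQ_k}$. We first extend these graph paper data.

Fix a weight $w$, and a ball $B$ of radius $t$ with $E$ in the interior of
$\frac12B$. For each $Q\in\gp_k$ such that $3Q$ meets $3B$, let $z_Q$ minimize $w$
on $Q$. Apply Theorem \ref{thm:3.3} to these points, with $D=1$ and the seminorms
$|f_Q-\xi|/(2^kw(z_Q))$ for $Q\in\cQ_k$, and $0$ for the other cubes. Put $a_Q=f_Q$
for $Q\in\cQ_k$ and $a_Q=Sf(z_Q)$ otherwise, and let $G=\sum a_Q\psi_Q$.

Suppose $f=\Lambda_kF$ with $F$ smooth and $|\nabla F|\leqslant w$. Then
$\Lip_dF\leqslant1$, and $|F_Q-F(z_Q)|\leqslant C2^kw(z_Q)$ by (\ref{eq:4.2}),
(\ref{eq:2.1}) and Proposition \ref{prop:3.1}b). Thus $\|(f,Sf)\|\leqslant C$. By
(\ref{eq:2.2}) and Proposition \ref{prop:3.1}b), adjacent cubes satisfy
$|a_Q-a_{Q'}|\leqslant C2^kw(z_Q)$, so $|\nabla G|\leqslant Cw$ on $3B$. Let $z$
minimize $w$ on $B$. Proposition \ref{prop:3.1} gives
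$|G(y)-G(z)|\leqslant Ct\,w(y)$ for $y\in B$. If $\chi$ is a standard cutoff
supported in $B$ and equal to $1$ on $\frac12B$, it follows that
\[
  T_wf=G(z)+\chi\,(G-G(z))
\]
satisfies (\ref{eq:2.4}). Near $E$ it equals $\sum_{Q\in\cQ_k}f_Q\psi_Q$, whatever
$w$ is. Theorem \ref{thm:2.2} therefore gives a linear map $T_k$ on $L^{1,p}$ that
depends only on $\Lambda_kF$ and satisfies
\begin{equation}\label{eq:4.3}
  \|\nabla T_kF\|_p\leqslant C\|\nabla F\|_p,\qquad
  T_kF=M_kF\text{ near }E,\qquad\text{where }M_kF=\sum_{Q\in\gp_k}F_Q\psi_Q .
\end{equation}

Now let $k\to-\infty$. By (\ref{eq:4.2}) and the Poincar\'e inequality,
$\|\nabla M_kF\|_p\leqslant C\|\nabla F\|_p$ and
$\|M_kF-F\|_p\leqslant C2^k\|\nabla F\|_p$, so $M_kF\to F$ weakly. The closed
subspace $I_E$ contains no nonzero constant, so $\|\nabla\cdot\|_p$ is an
equivalent norm on it. Hence $T_kF-M_kF$ is bounded in $I_E$. The weak limit $TF$
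of $T_kF$ thus defines a continuous linear map, with $TF-F\in I_E$ and
(\ref{eq:4.1}).

If $F$ vanishes near $E$, then $\Lambda_kF=0$ on all sufficiently fine sheets, so
$TF=0$. By the Havin--Bagby theorem \cite[Theorem 9.1.3]{AH}, a function in
$W^{1,p}(\dR^n)$ that vanishes q.e.\ on $E$ is a $W^{1,p}$ limit of functions in
$C_c^\infty(\dR^n\setminus E)$. Applying this to $\chi F$, we see that functions
vanishing near $E$ are dense in $I_E$. So $T$ annihilates $I_E$.

For unbounded $E$, take the weak limit as $N\to\infty$ of the operators $T^{(N)}$
for $E_N=E\cap B(0,N)$. For $N\geqslant N'$ we have $T^{(N)}F-F\in I_{E_{N'}}$.
This shows both that the sequence is bounded and that the limit has the right
trace.
\end{proof}

The restriction $p>1$ is needed. Peetre \cite{P} showed that there is no bounded
linear extension operator for traces of $W^{1,1}$ on a hyperplane.

\section{Approximate polynomial relations}\label{sec:5}

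From now on $m\geqslant2$ and $r>\max(1,n/2)$. Put $\kappa=\min(\frac12,2-n/r)>0$.
Until Theorem \ref{thm:6.2} the set $E$ is finite and all functions on $\dR^n$ are
smooth. Let $J^j_xF$ be the Taylor polynomial of degree $j$ at $x$. For a weight
$w$ and a ball $B$ of radius $t$, define
\begin{equation}\label{eq:5.1}
  e_B=w_Bt^m,\qquad|F|_B=\max_B\frac{|\nabla^mF|}w,\qquad\|F\|_B=\max_B|F|+e_B|F|_B .
\end{equation}
On $\cP$ the last expression is the maximum norm. If $B'\subset B$ has radius $t'$,
then (\ref{eq:2.2}) gives
\begin{equation}\label{eq:5.2}
  (t'/t)^me_B\leqslant e_{B'}\leqslant K(t'/t)^{m-2+\kappa}e_B,\qquad\|F\|_{B'}\leqslant K\|F\|_B .
\end{equation}

\begin{proposition}\label{prop:5.1}
Let $B$ be a ball of radius $t$.

a) On $B$ we have $|\nabla^jF|\leqslant Ct^{-j}\|F\|_B$ for $j\leqslant m-2$, and
\begin{equation}\label{eq:5.3}
  |\nabla^{m-1}F|\leqslant Ct^{1-m}(w/w_B)^{1/2}\|F\|_B .
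\end{equation}

b) If $B'=B(y,t')\subset B$ and $j\leqslant m-2$, then
$\|F-J^j_yF\|_{B'}\leqslant C(t'/t)^{j+\kappa}\|F\|_B$.

c) If $z\in B$, then $\|F-J_z^{m-1}F\|_B\leqslant C(w(z)/w_B)^{1/2}e_B|F|_B$.

d) If $|\nabla^j\chi|\leqslant t^{-j}$ on $B$ for $0\leqslant j\leqslant m$, then
$\|\chi F\|_B\leqslant C\|F\|_B$.
\end{proposition}
\begin{proof}
Scale so that $t=w_B=1$. By (\ref{eq:2.1}) the norm of $F$ in $W^{m,r}(B)$ is at
most $C\|F\|_B$, and $W^{m,r}(B)$ embeds in $C^{m-2,\kappa}(B)$. This gives the
first part of a), and together with (\ref{eq:5.2}) it gives b). It also bounds the
mean of $\nabla^{m-1}F$ on $B$. For $y\in B$ and $\tau\leqslant1$, (\ref{eq:2.2})
gives $w(y,\tau)\leqslant\min(w(y),C\tau^{-2})$. Splitting the integral at
$\tau=w(y)^{-1/2}$, as in Hedberg's inequality \cite[\S3.1]{AH}, we find
$W_y(1)\leqslant Cw(y)^{1/2}$. Now (\ref{eq:5.3}) follows from (\ref{eq:3.2}).

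By the Poincar\'e inequality and the same embedding, there is $P\in\cP$ with
$\|F-P\|_B\leqslant C|F|_B$. Applying a) to $F-P$ at $z$ proves c). Part d) follows
from a) and the Leibniz rule, since $1\leqslant w^{1/2}\leqslant w$ on $B$.
\end{proof}

For a function $f$ defined at least on $E\cap B$, let
\begin{equation}\label{eq:5.4}
  [f]_B=\inf\{\|F\|_B:F=f\text{ on }E\cap B\}.
\end{equation}
This is a norm on functions on $E\cap B$. Choose an Auerbach basis for the
restrictions of $\cP$, extend each basis element almost optimally, and subtract the
resulting linear extension from $P$. We obtain a linear map $P\mapsto\varphi_P$ on
$\cP$ with
\begin{equation}\label{eq:5.5}
  \varphi_P=0\text{ on }E\cap B,\qquad\|\varphi_P-P\|_B\leqslant C[P]_B .
\end{equation}
If $[P]_B$ is small compared with $\|P\|_B$, we think of $P=0$ as an approximate
relation satisfied by $E$. Relations of degree at most $m-2$ pass to smaller balls
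and improve there.

\begin{proposition}\label{prop:5.2}
There is a constant $\varepsilon>0$ with the following property. Let
$j\leqslant m-2$, and let $\Sigma\subset\cP_j$ be a subspace on which
$[P]_B\leqslant\varepsilon\|P\|_B$. Let $B$ have radius $t$ and
$B'=B(y,t')\subset B$. Then $\cP_j$ has a subspace of the same dimension on which
\begin{equation}\label{eq:5.6}
  [P']_{B'}\leqslant C(t'/t)^\kappa\|P'\|_{B'} .
\end{equation}
\end{proposition}
\begin{proof}
For $P\in\Sigma$ let $P'=J^j_y\varphi_P$. Since $P'-P=J_y^j(\varphi_P-P)$,
Proposition \ref{prop:5.1}a) gives $\|P'-P\|_B\leqslant C\varepsilon\|P\|_B$. Choose
$\varepsilon$ so that $C\varepsilon\leqslant\frac12$. Then $P\mapsto P'$ is
injective, and $\|P'\|_{B'}\geqslant C^{-1}(t'/t)^j\|P\|_B$. By Proposition
\ref{prop:5.1}b),
$[P']_{B'}\leqslant\|\varphi_P-P'\|_{B'}\leqslant C(t'/t)^{j+\kappa}\|P\|_B$.
\end{proof}

\begin{definition}\label{dfn:5.3}
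For $0\leqslant j\leqslant m-2$, let $\rho_j(B)$ be the largest dimension of a
subspace of $\cP_j$ on which $[P]_B\leqslant\varepsilon\|P\|_B$. Let
$\rho(B)=\sum_j\rho_j(B)$. A ball \emph{has type $k$} if every ball $B'$ contained
in it satisfies $\rho(B')\geqslant k$.
\end{definition}

By Proposition \ref{prop:5.2} there is a constant $A_0\geqslant1$ such that
\begin{equation}\label{eq:5.7}
  \rho_j(B')\geqslant\rho_j(B)\qquad\text{if }B'\subset B\text{ and }t'\leqslant t/A_0 .
\end{equation}
In particular, if $\rho(B(x,t))\geqslant k$ then $B(x,t/A_0)$ has type $k$.

\section{Higher order traces}\label{sec:6}

Let $c(B)$ be the infimum of the numbers $c$ for which there is a linear map
$T_B:\dR^E\to C^\infty$ with
\begin{equation}\label{eq:6.1}
  T_Bf=f\text{ on }E\cap\tfrac12B,\qquad\|T_Bf\|_B\leqslant c\,[f]_B .
\end{equation}
If $B$ contains at most one point of $E$, extension by a constant gives
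$c(B)\leqslant1$. If $B$ has radius $t$ and $N\geqslant2$, then a partition of unity
on $\frac12B$, together with (\ref{eq:5.2}) and Proposition \ref{prop:5.1}d), gives
\begin{equation}\label{eq:6.2}
  c(B)\leqslant C_N\sup_{x\in\frac12B}c(B(x,t/N)).
\end{equation}

\begin{theorem}\label{thm:6.1}
We have $c(B)\leqslant C$ for all finite sets $E$, all weights $w$ and all balls $B$.
\end{theorem}
\begin{proof}
Let $\Gamma_k$ be the supremum of $c(B)$ over all $E$, all $w$ and all balls of
type $k$. Every ball has type $0$. For large $k$ no ball has type $k$, and we set
$\Gamma_k=0$. So it is enough to derive a contradiction from $\Gamma_{k+1}<\infty$
and $\Gamma_k=\infty$.

\smallskip\noindent\emph{Step 1. A limiting space of relations.}
For each integer $\nu$, (\ref{eq:6.2}) with $N=2\nu^2$ gives a ball $B$ of type $k$
and radius $t$, and a point $x\in\frac12B$, with $c(B(x,t/(2\nu^2)))>\nu$. Translate
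and dilate so that $x=0$ and $t=2\nu$, and multiply $w$ by a constant. With
$U=B(0,1)$ and $U_*=B(0,1/\nu)$, we then have
\begin{equation}\label{eq:6.3}
  B(0,\nu)\text{ has type }k,\qquad w_U=1,\qquad c(U_*)>\nu .
\end{equation}
Both $E$ and $w$ depend on $\nu$. We take $\nu$ large and pass to subsequences when
needed. We will show that $c(U_*)$ stays bounded.

Choose $u_0\in(0,1/\nu)$ so that a ball of radius $u_0$ contains at most one point
of $E$. Let $u(x)$ be the supremum of $u_0$ and of all $t$ for which $B(x,t)$ has
type $k+1$. Since $\nu>\Gamma_{k+1}$ we have $u(0)\leqslant1/\nu$. Type is inherited
by smaller balls, so $u$ is $1$-Lipschitz, and
\begin{equation}\label{eq:6.4}
  c(B(x,u(x)/2))\leqslant\max(\Gamma_{k+1},1).
\end{equation}
We may assume that $d_j=\rho_j(B(0,\nu))$ does not depend on $\nu$. We have
$\sum d_j\geqslant k$, while $\rho(B(x,t))\leqslant k$ if $t>A_0u(x)$. So
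(\ref{eq:5.7}) forces
\begin{equation}\label{eq:6.5}
  \rho_j(B(x,t))=d_j\qquad\text{whenever }B(x,t)\subset U\text{ and }t>A_0u(x).
\end{equation}

The seminorms $[\,\cdot\,]_U$ on $\cP_{m-2}$ are bounded by the maximum norm, so we
may assume that they converge. Let $Z\subset\cP_{m-2}$ be the kernel of the limit.
Proposition \ref{prop:5.2}, applied to $U\subset B(0,\nu)$, shows that
$\dim(Z\cap\cP_j)\geqslant d_j$. On the other hand, let $Z'\subset Z$ be a subspace
on which $J^j_0$ is injective. For $P\in Z'$ and $t\leqslant1$,
\[
  [J_0^jP]_{B(0,t)}\leqslant K[P]_U+Ct^{j+1}\|P\|_U,\qquad
  \|J^j_0P\|_{B(0,t)}\geqslant c_{Z'}t^j\|P\|_U
\]
with $c_{Z'}>0$. Fixing a small $t$ and taking $\nu$ large, we get
$\dim Z'\leqslant d_j$ from (\ref{eq:6.5}). Thus $\dim J_0^jZ\leqslant d_j$. Since
$J_0^jZ$ contains $Z\cap\cP_j$, the two spaces are equal and have dimension $d_j$.

It follows that $Z=Z_0\oplus\dots\oplus Z_{m-2}$, with $Z_j$ in the space $\cH_j$ of
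homogeneous polynomials of degree $j$ in $y\in\dR^n$. By Proposition
\ref{prop:5.1}d), $y_iZ_j\subset Z_{j+1}$ for $j<m-2$. Define also
$Z_{m-1}=\sum_iy_iZ_{m-2}$. Give $\cP$ the inner product
$\langle P,R\rangle=(P(\partial)R)(0)$, with norm $|\cdot|$. Let $V_j$ be the
orthogonal complement of $Z_j$ in $\cH_j$, and let
\[
  V=V_0\oplus\dots\oplus V_{m-1}.
\]
The adjoint of multiplication by $y_i$ is $\partial_i$. So $V$ is closed under
differentiation, and hence invariant under translations as well as dilations. From
here on constants may also depend on $Z$ and $\Gamma_{k+1}$, but not on $\nu$.

\smallskip\noindent\emph{Step 2. There are no relations in $V\cap\cP_{m-2}$.}
Write $H^j_xG=\sum_{|\alpha|=j}\partial^\alpha G(x)y^\alpha/\alpha!\in\cH_j$, and let
$\pi_xG$ be the orthogonal projection of $\sum_{j\leqslant m-2}H_x^jG$ onto $Z$.
Thus $\pi_xG=0$ means that $J_x^{m-2}G\in V$.

Let $\Phi=\{\varphi_l:l\in Z\}$, with $\varphi_l$ as in (\ref{eq:5.5}) for the ball
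$U$. Its elements vanish on $E\cap U$. For $|x|\leqslant10/\nu$, Proposition
\ref{prop:5.1}a) shows that $l\mapsto\pi_x\varphi_l$ tends uniformly to the identity
of $Z$ as $\nu\to\infty$. So there is a unique $\varphi^x_l\in\Phi$, linear in $l$
and smooth in $x$, with
\begin{equation}\label{eq:6.6}
  \pi_x\varphi_l^x=l,\qquad\text{and it satisfies}\quad
  \|\varphi_l^x-l(\cdot-x)\|_U\leqslant\eta|l|,
\end{equation}
where $\eta=\eta_\nu\to0$.

We claim that there are constants $\sigma>0$ and $A\geqslant 2A_0$ such that, for
$|x|\leqslant2/\nu$ and $B=B(x,t)$ with $Au(x)\leqslant t\leqslant\frac12$,
\begin{align}
  \|\varphi_l^x-l(\cdot-x)\|_B&\leqslant\sigma t^j|l|&&\text{for }l\in Z_j,\label{eq:6.7}\\
  [P]_B&\geqslant\sigma\|P\|_B&&\text{for }P\in V\cap\cP_j,\label{eq:6.8}
\end{align}
for all $j\leqslant m-2$. We use induction on $j$, enlarging $A$ at each stage. For
$j=-1$ there is nothing to prove.

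Suppose (\ref{eq:6.8}) holds in degree $j-1$ with the constant $A'$. Let $l\in Z_j$
and $P=J_x^{j-1}\varphi_l^x$, with $P=0$ if $j=0$. By (\ref{eq:6.6}),
$P\in V\cap\cP_{j-1}$. Parts a) and b) of Proposition \ref{prop:5.1}, applied to
$\varphi_l^x-l(\cdot-x)$ on $U$, give
\begin{equation}\label{eq:6.9}
  \|\varphi_l^x-l(\cdot-x)-P\|_{B(x,t)}\leqslant C\eta t^j|l|\qquad\text{for }0<t\leqslant\tfrac12 .
\end{equation}
At $t_1=A'u(x)$ this implies $[P]_{B(x,t_1)}\leqslant Ct_1^j|l|$, and hence
$\|P\|_{B(x,t_1)}\leqslant C\sigma^{-1}t_1^j|l|$. Since $P$ has degree at most $j-1$,
\[
  \|P\|_{B(x,t)}\leqslant C\sigma^{-1}(t_1/t)\,t^j|l|\qquad\text{for }t\geqslant t_1 .
\]
With (\ref{eq:6.9}) this proves (\ref{eq:6.7}) in degree $j$, once $A/A'$ and $\nu$
are large.

Now suppose (\ref{eq:6.8}) fails for some $P\in V\cap\cP_j$. Consider the polynomials
\[
  R=aP+\sum_{i\leqslant j}l_i(\cdot-x),\qquad a\in\dR,\ l_i\in Z_i .
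\]
After the substitution $y\mapsto x+ty$ the summands are orthogonal. So these
polynomials form a space of dimension $d_j+1$, and
$\|aP\|_B+\sum t^i|l_i|\leqslant C_1\|R\|_B$ with $C_1=C_1(m,n)$. By (\ref{eq:6.7}),
$[R]_B\leqslant C_1\sigma\|R\|_B$. With the choice $\sigma=\varepsilon/C_1$ this
contradicts (\ref{eq:6.5}). The claim is proved.

\smallskip\noindent\emph{Step 3. Approximations in $V$ with slowly varying leading terms.}
By the leading term of a polynomial in $\cP$ we mean its component in $\cH_{m-1}$.
Let $\|F\|_U\leqslant1$. We construct a smooth function
$\xi:B(0,10/\nu)\to V_{m-1}$ with two properties. First,
\begin{equation}\label{eq:6.10}
  |\nabla\xi|\leqslant Cw .
\end{equation}
Second, let $|z|\leqslant2/\nu$ and $B=B(z,t)$, with $Au(z)\leqslant t\leqslant\frac12$
and $w(z)\leqslant C_2w_B$. Then
\begin{equation}\label{eq:6.11}
  [F-P]_B\leqslant Ce_B\quad\text{for some }P\in V\text{ with leading term }\xi(z),
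\end{equation}
where $C$ depends also on $C_2$.

Put $F^x=F-\varphi^x_{\pi_xF}$, so that $\pi_xF^x=0$. Let $G^x$ stand for either $F^x$,
or $\varphi_l^x$ with a fixed $l$ of norm at most $1$. In both cases
$\|G^x\|_U\leqslant C$, the projection $\pi_xG^x$ is independent of $x$, and the
derivative $\dot G^x$ with respect to the parameter $x_i$ lies in $\Phi$.
Differentiating the projection gives $\pi_x\dot G^x=-\pi_x(\partial_iG^x)$. The right
side involves derivatives of $G^x$ at $x$ of order at most $m-1$. Hence
$\|\dot G^x\|_U\leqslant Cw(x)^{1/2}$ by (\ref{eq:6.6}) and Proposition
\ref{prop:5.1}a). Using Proposition \ref{prop:5.1}a) again, we obtain
\begin{equation}\label{eq:6.12}
  |H^{m-1}_xG^x|+|\nabla_x(H_x^{m-2}G^x)|\leqslant Cw(x)^{1/2},\qquad
  |\nabla_x(H_x^{m-1}G^x)|\leqslant Cw(x).
\end{equation}

Choose linear maps $l_i:Z_{m-1}\to Z_{m-2}$ with $\sum_iy_il_i(h)=h$. Define
\[
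  M_xh=\sum_iy_iH_x^{m-2}\varphi^x_{l_i(h)}\in\cH_{m-1}.
\]
By (\ref{eq:6.6}) and (\ref{eq:6.12}) we have $|M_xh-h|\leqslant C\eta|h|$ and
$|\nabla_xM_x|\leqslant Cw^{1/2}$. So there is a unique $h(x)\in Z_{m-1}$ with
\begin{equation}\label{eq:6.13}
  \xi(x):=H_x^{m-1}F^x-M_xh(x)\in V_{m-1}.
\end{equation}
Moreover $|h|\leqslant Cw^{1/2}$ and $|\nabla h|\leqslant Cw$ by (\ref{eq:6.12}). This
proves (\ref{eq:6.10}).

For (\ref{eq:6.11}), let $h=h(z)$ and
$\psi(y)=\sum_i(y_i-z_i)\varphi^z_{l_i(h)}(y)$. Then $\psi$ vanishes on $E\cap U$, and
$H_z^{m-1}\psi=M_zh$. We have $|h|\leqslant Cw_B^{1/2}$, and $tw_B^{1/2}\leqslant C$ by
(\ref{eq:2.2}). So (\ref{eq:5.3}) gives
\[
  |\nabla^m\psi|\leqslant C|h|(tw+w^{1/2})\leqslant Cw\qquad\text{on }B .
\]
For $l\in Z_{m-2}$ and $j<m-2$, (\ref{eq:6.7}) implies
$|H^j_z\varphi^z_l|\leqslant Ct|l|$. Therefore
$|\pi_z\psi|\leqslant Ct|h|\leqslant Ctw_B^{1/2}$. It follows that
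$\varphi=\varphi^z_{\pi_z\psi}$ satisfies $\|\varphi\|_U\leqslant Ctw_B^{1/2}\leqslant C$,
and $|H_z^{m-1}\varphi|\leqslant Ctw_B$ by (\ref{eq:5.3}). The function
$G=F^z-\psi+\varphi$ equals $F$ on $E\cap B$, and
\[
  |G|_B\leqslant C,\qquad\pi_zG=0,\qquad|H_z^{m-1}G-\xi(z)|\leqslant Ctw_B .
\]
Let $P$ be $J_z^{m-2}G$ plus the translate by $z$ of the polynomial $\xi(z)$. Then
$P\in V$, and $\|G-P\|_B\leqslant Ce_B$ by Proposition \ref{prop:5.1}c). This proves
(\ref{eq:6.11}).

\smallskip\noindent\emph{Step 4. Linear selection and gluing.}
We show that there is a linear map $f\mapsto G$ with
\begin{equation}\label{eq:6.14}
  G=f\text{ on }E\cap U_*,\qquad|G|_{U_*}\leqslant C[f]_U .
\end{equation}
Since $u$ is positive and $1$-Lipschitz, the Whitney construction gives finitely many
balls $B_i=B(x_i,u_i/2)$, with $x_i\in U_*$ and $u_i=u(x_i)$, that have bounded
overlap. It also gives smooth functions $\theta_i$, supported in $\frac12B_i$, with sum
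$1$ on $U_*$ and $|\nabla^j\theta_i|\leqslant Cu_i^{-j}$ for $j\leqslant m$. Write
$i\sim j$ if $B_i$ meets $B_j$. In that case $u_j\leqslant3u_i$.

Let $z_i$ minimize $w$ on $B_i$, and put $B_i^+=B(z_i,10Au_i)$ and $e_i=e_{B_i}$. If
$i\sim j$, then $B_i^+$ contains $B(x_j,Au_j)$, and $w(z_i)$ and $w(z_j)$ are comparable
by (\ref{eq:2.2}). So are $e_i$ and $e_j$. Also $|z_i|\leqslant2/\nu$, and by
(\ref{eq:2.2}) the balls $B_i^+$ are admissible in (\ref{eq:6.11}). Attach to $z_i$ the
following seminorm on $\dR^E\times V_{m-1}$:
\[
  N_i(f,\xi)=e_i^{-1}\inf\{[f-P]_{B_i^+}:P\in V\text{ has leading term }\xi\}.
\]

Suppose $[f]_U<1$. Step 3 provides a function $\xi$ with $N_i(f,\xi(z_i))\leqslant C$.
By (\ref{eq:6.10}) and Proposition \ref{prop:3.1}, it has $\Lip_d\xi\leqslant C$ on the
points $z_i$. Theorem \ref{thm:3.3} replaces $\xi$ by a function $Sf$ that is linear in
$f$ and satisfies bounds of the same form. The one point case of that theorem then
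supplies the terms of lower degree. We obtain $P_i\in V$, linear in $f$, with leading
term $Sf(z_i)$ and
\begin{equation}\label{eq:6.15}
  [f-P_i]_{B_i^+}\leqslant Ce_i .
\end{equation}

Let $i\sim j$ and $B=B(x_j,Au_j)$. By Proposition \ref{prop:3.1}b), the leading term of
$P_i-P_j$ has norm at most $Cd(z_i,z_j)\leqslant Cu_iw(z_i)$. Its translate $R$ by $x_j$
therefore satisfies $\|R\|_B\leqslant Ce_i$. Now $P_i-P_j-R$ lies in $V\cap\cP_{m-2}$,
and $[P_i-P_j-R]_B\leqslant Ce_i$ by (\ref{eq:6.15}). From (\ref{eq:6.8}) we conclude
that $\|P_i-P_j\|_B\leqslant Ce_i$, and hence
\begin{equation}\label{eq:6.16}
  \|P_i-P_j\|_{B_i}\leqslant Ce_i .
\end{equation}
Using the operators provided by (\ref{eq:6.4}), put
\[
  G_i=P_i+T_{B_i}(f-P_i),\qquad G=\sum_i\theta_iG_i .
\]
Then $G=f$ on $E\cap U_*$. By (\ref{eq:6.15}) and (\ref{eq:6.16}),
$\|G_i-P_j\|_{B_i}\leqslant Ce_i$ for $i\sim j$. On $B_j\cap U_*$ we have
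$G-P_j=\sum_{i\sim j}\theta_i(G_i-P_j)$, so $|\nabla^mG|\leqslant Cw$ there by
Proposition \ref{prop:5.1}d). This proves (\ref{eq:6.14}).

\smallskip\noindent\emph{Step 5. The contradiction.}
Let $\chi$ be a standard cutoff supported in $U_*$ and equal to $1$ on $\frac12U_*$.
Since $e_U=1$ and $e_{U_*}\leqslant K$, Proposition \ref{prop:5.1}d) gives
$[\chi f]_U\leqslant Ce_{U_*}^{-1}[f]_{U_*}$. Let $G$ be the function that
(\ref{eq:6.14}) assigns to $\chi f$. Let $P=J_z^{m-1}G$, where $z$ minimizes $w$ on
$U_*$. By Proposition \ref{prop:5.1}c), $\|G-P\|_{U_*}\leqslant C[f]_{U_*}$, and
therefore $[P]_{U_*}\leqslant C[f]_{U_*}$. With $\varphi_P$ as in (\ref{eq:5.5}) for the
ball $U_*$, the linear map $f\mapsto G-\varphi_P$ satisfies (\ref{eq:6.1}) on $U_*$
with a constant independent of $\nu$. This contradicts (\ref{eq:6.3}).
\end{proof}

\begin{theorem}\label{thm:6.2}
a) Let $m\geqslant2$ and $\max(1,n/2)<p<\infty$, and let $E\subset\dR^n$ be any set.
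There is a linear map $T$ from the traces of $L^{m,p}$ on $E$ into $L^{m,p}$, with
$Tf=f$ on $E$, that satisfies (\ref{eq:1.2}) with $C=C(m,n,p)$.

b) Part a) and Theorem \ref{thm:4.1} remain true for $W^{m,p}(\dR^n)$ with its usual
norm.
\end{theorem}
\begin{proof}
a) Take $r$ midway between $\max(1,n/2)$ and $p$, and $K$ as in Example \ref{ex:1}.
Suppose first that $E$ is finite, and choose a ball $B$ with $E\subset\frac12B$. Fix a
weight $w$. By the one point case of Theorem \ref{thm:3.3} and Proposition
\ref{prop:5.1}c), there is $P\in\cP$, linear in $f$, with
$[f-P]_B\leqslant Ce_B|F|_B$ for every smooth extension $F$ of $f$. Let $\chi$ be a
standard cutoff supported in $B$ and equal to $1$ on $\frac12B$. By Theorem
\ref{thm:6.1} and Proposition \ref{prop:5.1}d),
\[
  T_wf=P+\chi\,T_B(f-P)
\]
extends $f$ and satisfies (\ref{eq:2.4}) with $\Lambda F=F|_E$. This $\Lambda$ is
continuous because $p>n/m$. A convex combination of extension operators is an
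extension operator, so Theorem \ref{thm:2.2} gives the result.

For general $E$ choose increasing finite subsets $E_N$ whose union is dense in $E$,
and let $T^{(N)}$ be the corresponding operators. Let $\cP_E$ be the space of
polynomials in $\cP$ that vanish on $E$. We may assume that every polynomial in $\cP$
vanishing on $E_1$ lies in $\cP_E$. If $\Pi$ is a continuous projection of $L^{m,p}$
onto $\cP_E$, then $\|\nabla^mF\|_p+\max_{E_1}|F|+|\Pi F|$ is an equivalent norm on
$L^{m,p}$. So the sequence $(1-\Pi)T^{(N)}(f|_{E_N})$ is bounded. Its weak limit $Tf$
satisfies (\ref{eq:1.2}). It equals $f$ on each $E_N$, and hence on $E$ by continuity.

b) For $Q\in\gp_0$, let $T_Q$ be the homogeneous operator for the union of $E$ and the
complement of the interior of $3Q$. If $f$ is the trace of $F$, then $\psi_Qf$,
extended by zero, is the trace of $\psi_QF$ on this larger set. The function
$T_Q(\psi_Qf)$ vanishes outside $3Q$. So its $W^{m,p}$ norm is at most
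$C\|\nabla^m(\psi_QF)\|_p\leqslant C\|F\|_{W^{m,p}(2Q)}$. The cubes $3Q$ have bounded
overlap, so $\sum_QT_Q(\psi_Qf)$ is the required extension.
\end{proof}

The argument is not constructive. It gives no explicit constant for $m\geqslant2$, and
no algorithm. Apart from making the traces continuous, the hypothesis $p>n/2$ enters
through (\ref{eq:5.2}) and Proposition \ref{prop:5.1}. It makes all relations of degree
at most $m-2$ persist on smaller balls, so that only the leading terms have to be
selected. For $n/m<p\leqslant n/2$ the terms of several degrees would have to be
selected together, each in its own metric. We do not know how to do this.

\end{document}
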